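\documentclass{amsart}
\usepackage{amssymb}
\newcommand\RR{\mathbb{R}}
\newcommand\Cinf{{\mathcal C}^{\infty}}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\cD{{\mathcal D}}
\newcommand\cE{{\mathcal E}}
\newcommand\cB{{\mathcal B}}
\newcommand\cL{{\mathcal L}}
\newcommand\cU{{\mathcal U}}
\newcommand\bn{\mathbf{n}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\Id{\operatorname{Id}}
\newcommand\supp{\operatorname{supp}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}
\title[Trapping by diffraction]
{Trapping of waves by diffraction on manifolds with corners}
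\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that diffraction alone can trap waves for superpolynomially long
times. For each $n\geq 3$ we construct an obstacle in $\RR^n$ whose exterior is
a $\Cinf$ manifold with corners, such that all reflected rays and all their
local limits escape in a bounded time, while the Dirichlet Laplacian has
resonances with $\im\lambda=O(|\lambda|^{-\infty})$. Thus the non-trapping half
of the Lax-Phillips conjecture fails in the presence of corners: there is no
resonance-free strip, no polynomial resolvent bound, and no polynomial rate of
local energy decay. We also construct a planar domain with two corners in which
control of all geometric rays does not imply observability. The proof combines
explicit standing waves in a wedge with an optical system focusing one edge onto
another.
\end{abstract}

\maketitle

\section{Introduction}
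In this paper we construct obstacles which let every ray of geometrical optics
escape, and which nevertheless trap waves. By a domain with corners we mean a
closed set $M\subset\RR^n$, with connected interior and compact boundary, which
near each boundary point is given by one or two inequalities $\rho_i\geq 0$, the
$\rho_i$ being $\Cinf$ with independent differentials. The points at which two
of them vanish form the {\em edge} of $M$. We call $M$ exterior if its complement
is bounded. Let $\Delta$ be the positive Euclidean Laplacian, with the Dirichlet
domain
\[
\cD(M)=\{u\in H^1_0(M):\ \Delta u\in L^2(M)\}.
\]

Lax and Phillips \cite{LP} conjectured that the decay of waves in an exterior
domain is governed by the sojourn times of reflected rays. If $\pa M$ is smooth,
the non-trapping half of this picture follows from the propagation theorem of
Melrose and Sj\"ostrand \cite{MS}, see \cite{Me,MRS}. Namely, if no generalized
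ray is trapped, then the cut-off resolvent is $O(\lambda^{-1})$ at high
frequency, the resonances recede from the real axis, and for odd $n$ the local
energy decays exponentially.

With corners there are two kinds of rays to consider. Vasy \cite{Va}, and in the
analytic category Lebeau \cite{Le}, proved that singularities travel along
generalized broken bicharacteristics. These may leave a corner in any direction
compatible with conservation of tangential momentum, so they are very often
trapped. The {\em geometric} rays are the much smaller class which can be
approximated locally by rays missing the corners. Melrose and Wunsch \cite{MW}
for cones, and Melrose, Vasy and Wunsch \cite{MVW} for corners, showed that the
remaining, diffracted, rays carry weaker singularities under a nonfocusing
hypothesis on the solution.

Accordingly, trapping by diffraction has been found to be very weak. Baskin and
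Wunsch \cite{BW} obtained the non-trapping resolvent estimate, and a logarithmic
resonance-free region, on conic manifolds on which the geometric rays escape,
assuming that no three cone points are collinear and no two are conjugate. The
size of that region was determined in \cite{Ga,HW}; earlier, Burq \cite{Bu} had
found resonances on logarithmic curves generated by a single corner. As noted in
the introduction of \cite{GW}, such results suggest that when diffraction is the
only source of trapping, resonances come no closer to the real axis than a
logarithmic curve. We show that this is false on manifolds with corners.

Our result is the stronger the more curves are admitted as rays, so we adopt a
generous definition, based on the formulation of elastic impacts by measures as
in \cite{Sc}.

\begin{Def}\label{Def:ray}
A {\em ray} of $M$ is a Lipschitz map $\gamma$ from an open interval to $M$, with
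$|\gamma'|=1$ almost everywhere, such that locally
\begin{equation}\label{eq:ray}
\gamma''=\sum_i\nabla\rho_i(\gamma)\,\mu_i,
\end{equation}
where $\mu_i\geq 0$ is a Radon measure supported in $\{t:\rho_i(\gamma(t))=0\}$.
A ray is {\em geometric} if, near each time at which it meets the edge with a
velocity not tangent to the edge, it is a uniform limit of rays missing the edge.
An exterior domain is {\em geometrically non-trapping} if, for every ball, the
lengths of the geometric rays contained in that ball are bounded.
\end{Def}

By \eqref{eq:ray} the velocity is locally of bounded variation, so it has
one-sided limits. Ordinary billiard trajectories, the generalized rays of
\cite{MS}, and all curves which are locally limits of these, are geometric rays.
As in \cite{BW}, the approximating rays may be chosen anew at each encounter with
the edge.

We can now state the main result.

\begin{thm*}(See Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.)
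For every $n\geq 3$ there is a geometrically non-trapping exterior domain with
corners $M\subset\RR^n$, together with $\lambda_j\to\infty$ and $u_j\in\cD(M)$
supported in a fixed compact set, such that
\[
\|u_j\|_{L^2}=1,\qquad \|(\Delta-\lambda_j^2)u_j\|_{L^2}\leq\lambda_j^{-j}.
\]
In particular, $\Delta$ has resonances at distance $O(\lambda_j^{-\infty})$ from
$\lambda_j$.
\end{thm*}

Quasimodes of this accuracy are usually associated with stable closed rays.
There is also a counterpart in control theory. In Theorem~\ref{thm:control} we
show that the theorem of Bardos, Lebeau and Rauch \cite{BLR} fails in a planar
domain with two corners if control is only required of the geometric rays. So the
diffracted rays of \cite{Va} cannot be discarded even at the level of energy.

To explain the mechanism, consider the wedge $|\theta|\leq\pi/3$. A geometric ray
which reaches the tip along $\theta=\theta_-$ leaves along $\theta=\theta_+$ with
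\begin{equation}\label{eq:law}
|\theta_-|+|\theta_+|=\pi/3.
\end{equation}
Hence all rays arriving inside the sector $|\theta|<\pi/6$ leave outside it.
In contrast, a converging wave with angular profile $(\cos3\theta)_+^{-1/2}$,
which is supported in that sector, is sent back with {\em the same} profile. This
profile just fails to be square integrable. Mollifying it gives standing waves
for which an arbitrarily small fraction of the energy lies on rays that return
within the beam. We join two wedges, carrying two different mollifications, by
mirrors that transform one profile into the other. The wave then goes back and
forth indefinitely, while the few rays returned by one wedge are ejected by the
other. That a focused wave need not become smoother on diffraction is pointed out
in \cite[Section~1.2]{MVW}; the point here is that asymptotically all of its
energy can be retained, although no geometric ray survives.

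The paper proceeds as follows. Section~\ref{sec:rays} contains two facts about
limits of rays, and Section~\ref{sec:wedge} the standing waves. In
Section~\ref{sec:optics} we build the planar optical system, and in
Section~\ref{sec:obstacle} we place it in an obstacle which is non-trapping, and
stays so when the mirrors are perturbed. In Section~\ref{sec:quasimodes} we
perturb the mirrors so as to trap the wave to any given order. The theorems are
assembled in Section~\ref{sec:trapping}.

Several ingredients are known. Separation of variables in a cone is as in Cheeger
and Taylor \cite{CT}. The reshaping of a parallel beam by two mirrors is a
standard device, see Glimm and Oliker \cite{GO} and Plakhov, Tabachnikov and
Treschev \cite{PTT}. A separate trap for each frequency of a sequence is used,
for obstacles with infinitely many cavities, by Chandler-Wilde and Sadeghi
\cite{CS}. The passage from quasimodes to resonances is due to Tang and Zworski
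\cite{TZ}. What is new is the pair of profiles which separates waves from rays,
and its realization to all orders in a non-trapping obstacle. The examples are not
generic, and their boundaries are not piecewise analytic. We make no claim about
Neumann conditions or about exterior domains in the plane.

\section{Limits of rays}\label{sec:rays}
A ray which arrives transversally at a boundary point off the edge is reflected
specularly: its velocity jumps by a multiple of the normal, keeps its length, and
cannot point out of $M$. Apart from this we only need to know how rays behave
under limits.

\begin{lemma}\label{lemma:limit}
Suppose that $\Psi_k$ are diffeomorphisms of $\RR^n$ tending to $\Id$ in $C^1$,
and that $\gamma_k$ are rays of $\Psi_k(M)$ converging locally uniformly to
$\gamma$. Then $\gamma$ is a ray of $M$.
\end{lemma}

\begin{proof}
We use the defining functions $\rho_i\circ\Psi_k^{-1}$. Near a given boundary
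point there is a constant vector $e$ whose inner products with their gradients
are bounded below by some $c>0$. Thus
$c\sum_i\mu_{i,k}\leq(e\cdot\gamma_k)''$, and the $\mu_{i,k}$ have locally bounded
mass. Along a subsequence they converge weakly, and the limits satisfy
\eqref{eq:ray} and the support condition. Also, $\gamma_k'$ is locally bounded in
variation, so a subsequence converges almost everywhere, giving $|\gamma'|=1$.
\end{proof}

Let $W=\{r(\sin\theta,\cos\theta):\ r\geq0,\ |\theta|\leq\pi/3\}$, and let
$(x(t),z(t))$ be a ray of $W\times\RR^{n-2}$. Then $z$ is affine and $v=|x'|$ is
constant. As $x$ is orthogonal to the normal on each side of $W$,
\begin{equation}\label{eq:virial}
(|x|^2)''=2v^2.
\end{equation}
If $v>0$ and $x(t_0)=0$, then $|x|=v|t-t_0|$, so $\theta$ has constant values
$\theta_\pm$ for $\pm(t-t_0)>0$. We say that the ray {\em obeys the corner law} if
\eqref{eq:law} holds at any such $t_0$. This is a local condition, and it is void
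for rays missing the edge.

\begin{lemma}\label{lemma:law}
In $W\times\RR^{n-2}$, a locally uniform limit of rays obeying the corner law
obeys it too. In particular, geometric rays obey the corner law.
\end{lemma}

\begin{proof}
For $|\theta_\pm|\leq\pi/3$, \eqref{eq:law} is equivalent to
$\cos3\theta_+=-\cos3\theta_-$. Let $t_0$ be as above for the limit. By
\eqref{eq:virial}, on a small interval $[t_0-\delta,t_0+\delta]$ we have
$|x_k|^2=v_k^2(t-t_k)^2+b_k^2$, with $v_k\to v$, $t_k\to t_0$, $b_k\to0$. If
$b_k=0$, the angles $\theta_k(t_0\pm\delta)$ satisfy the relation by hypothesis.
If $b_k>0$, then $|\theta_k'|=v_kb_k/|x_k|^2$, whose integral $\alpha_k$ over the
interval tends to $\pi$. The sign of $\theta'_k$ changes precisely at the
reflections. Since $\cos3\theta$ is even about $\pm\pi/3$, unfolding gives
\[
\cos3\theta_k(t_0+\delta)=\cos 3\big(\theta_k(t_0-\delta)\pm\alpha_k\big).
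\]
In either case the relation holds in the limit.
\end{proof}

\section{Standing waves in a wedge}\label{sec:wedge}
Put $\nu_k=\frac32+6k$, $k\geq0$. The functions $\cos\nu_k\theta$ vanish on the
sides of $W$, and they all acquire the same phase on passing through the tip, as
$e^{-i\pi\nu_k}$ is independent of $k$. We look for combinations of them with
small support. The boundary value from $\im\theta>0$ of
\[
e^{3i\theta/2}(1+e^{6i\theta})^{-1/2}
=\sum_{k\geq0}\binom{-1/2}{k}e^{i\nu_k\theta}
\]
exists in $L^1_{\mathrm{loc}}(\RR)$. It equals $(2\cos3\theta)^{-1/2}$ for
$|\theta|<\pi/6$, and it is purely imaginary for $\pi/6<|\theta|<\pi/2$. Let $f^0$
be its real part. Let $\beta(t)=c\exp(-1/(1-t^2))$ for $|t|<1$, extended by zero,
with $\int\beta=1$. For $0<\eta\leq\pi/12$ define
\[
f^\eta=f^0*\eta^{-1}\beta(\cdot/\eta)\quad\text{on }[-\pi/3,\pi/3].
\]
Then $f^\eta$ is even, it is positive for $|\theta|<\pi/6+\eta$ and zero
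elsewhere, and
\begin{equation}\label{eq:series}
f^\eta(\theta)=\sum_{k\geq0}c_k\cos\nu_k\theta,
\qquad c_k\in\RR,\quad c_k=O(k^{-\infty}).
\end{equation}

We say that a function {\em vanishes exponentially} at an endpoint of an interval
if, in terms of the distance $t$ to that endpoint, it has the form
$t^qe^{-c/t}g(t)$ for small $t$, with $c>0$, $q\in\RR$, and $g$ smooth and
positive up to $t=0$. For $a<1$ and $g$ smooth and positive, the substitution
$\sigma=t/(1+tv)$, $0<v<\infty$, shows that
\begin{equation}\label{eq:flat}
\int_0^t\sigma^qe^{-c/\sigma}(t-\sigma)^{-a}g(\sigma,t)\,d\sigma
=t^{q+2-2a}e^{-c/t}\tilde g(t),
\end{equation}
with $\tilde g$ smooth and positive up to $t=0$. Taking $q=0$, $a=1/2$, we see
that $f^\eta$ vanishes exponentially at both ends of its support, with exponent
$q=1$ for every $\eta$.

Let $f_1=f^{\pi/12}/\|f^{\pi/12}\|_{L^2}$ and $f_2=f^\eta/\|f^\eta\|_{L^2}$, and
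write
\[
I_i=\supp f_i,\qquad m_i(\theta)=\int_{|\theta|}^{\pi/3}f_i^2.
\]

\begin{lemma}\label{lemma:profiles}
If $\eta$ is sufficiently small, then
\begin{equation}\label{eq:tails}
m_2(\pi/6-\eta)<m_1(\pi/6).
\end{equation}
The increasing map $\varphi:I_1\to I_2$ which carries $f_1^2\,d\theta$ to
$f_2^2\,d\theta$ is a $\Cinf$ diffeomorphism of the closed intervals, and
$m_2\circ\varphi=m_1$.
\end{lemma}

\begin{proof}
We have $f^\eta\leq C\eta^{-1/2}$, so the integral of $(f^\eta)^2$ over
$[\pi/6-\eta,\pi/6+\eta]$ is bounded as $\eta\to0$. But
$\|f^\eta\|_{L^2}\to\infty$ by Fatou's lemma, as $f^0\notin L^2$. This gives
\eqref{eq:tails}.

The map $\varphi$ is odd, satisfies $m_2\circ\varphi=m_1$, and is a diffeomorphism
of the interiors. By \eqref{eq:flat}, $m_i=t^4e^{-c_i/t}g_i(t)$ at distance $t$
from an endpoint. If $\varphi$ sends the distance $t$ to the distance $t\xi$, the
equation $m_2\circ\varphi=m_1$ reads
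\[
c_2/\xi-c_1=t\big(4\log\xi+\log g_2(t\xi)-\log g_1(t)\big).
\]
By the implicit function theorem it has a smooth solution $\xi(t)$ with
$\xi(0)=c_2/c_1>0$, which proves the claim at the endpoints.
\end{proof}

We fix such an $\eta$ from now on, and turn the profiles into waves. The frequency
is $\lambda=h^{-1}$.

\begin{lemma}\label{lemma:wedge}
Let $f=f_1$ or $f_2$, and let $\chi\in\Cinf_c(\RR^{n-2})$ be real ($\chi=1$ if
$n=2$). There are finite linear combinations $a_k$ of functions
$r^jf^{(l)}(\theta)\pa^\alpha\chi(z)$, $j\in\mathbb Z$, with $a_0=f\chi$, such that
the following holds. For every $N\geq 0$ there are real functions $u=u_h$ on
$W\times\RR^{n-2}$, locally in $H^1$, vanishing on the boundary and for
$z\notin\supp\chi$, with $(\Delta-h^{-2})u=O(h^N)$ uniformly for $r\leq1$, and
\begin{equation}\label{eq:far}
u=\re\Big(e^{ir/h}r^{-1/2}\sum_{k\leq N}h^ka_k\Big)+O(h^{N+1})
\end{equation}
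for $r$ in compact subsets of $(0,\infty)$. Each derivative of the remainder in
\eqref{eq:far} costs at most a factor $h^{-1}$.
\end{lemma}

\begin{proof}
Write $f$ as in \eqref{eq:series}, and set
\[
v(\xi,\theta)=\sum_k(-1)^{k+1}c_kJ_{\nu_k}(\xi)\cos\nu_k\theta.
\]
The orders are half-integers, and $\pi\nu_k/2+\pi/4=(3k+1)\pi$, so Hankel's
expansion is the finite sum
\[
(-1)^{k+1}J_{\nu_k}(\xi)=\sqrt{\frac2{\pi\xi}}\,
\re\Big(e^{i\xi}\sum_l i^l\alpha_l(\nu_k)\xi^{-l}\Big),\quad
\alpha_l(\nu)=\prod_{j=1}^l\frac{4\nu^2-(2j-1)^2}{8j}.
\]
For $\xi\geq1$, the error made by stopping at $l=N$, and any fixed derivative of
it, is at most $\xi^{-N-3/2}$ times a polynomial in $\nu_k$. For $\xi\geq\nu_k^2$
this follows from $|\alpha_l(\nu_k)|\leq(\nu_k^2/2)^l/l!$. For
$1\leq\xi\leq\nu_k^2$ it follows from $|J_\nu|\leq1$ and
$\xi J_\nu'=\nu J_\nu-\xi J_{\nu+1}$. We may therefore sum over $k$. Since
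$\alpha_l$ is a polynomial in $\nu^2$, we obtain a termwise differentiable
expansion of $v$ whose coefficients are combinations of derivatives of $f$. The
last two properties of $J_\nu$ also give
$|(\xi\pa_\xi)^lv|\leq C_l(1+\xi)^l$ for all $\xi\geq0$. As $\nu_k\geq3/2$, the
functions $(\xi\pa_\xi)^lv$ are $C^1$ up to the tip of the wedge.

Now $v_E=v(\sqrt E\,r,\theta)$ solves $\Delta_xv_E=Ev_E$, so
$(\Delta_x-E)\pa_E^lv_E=l\,\pa_E^{l-1}v_E$. Define
\[
u=\sqrt{\frac{\pi}{2h}}\ \sum_{l\leq N+1}\frac1{l!}\,
\pa_E^lv_E\big|_{E=h^{-2}}\,(-\Delta_z)^l\chi.
\]
On applying $\Delta-h^{-2}$ the sum telescopes. What remains is $O(h^N)$, because
$\pa_E^lv_E=O(h^l)$ for $r\leq1$. Inserting the expansion of $v$ gives
\eqref{eq:far}. The $l$th summand first contributes at order $h^l$, so the $a_k$
do not depend on $N$.
\end{proof}

As $N$ is arbitrary, $e^{ir/h}r^{-1/2}\sum h^ka_k$ is a formal solution of
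$(h^2\Delta-1)u=0$.

\section{The optical system}\label{sec:optics}
This section takes place in the plane, with coordinates $x=(x_1,x_2)$ and standard
basis $e_1,e_2$. For a large constant $L$, let
\[
O_1=(0,0),\quad W_1=W,\qquad O_2=(2L,L),\quad W_2=O_2-W,
\]
each wedge having the polar coordinates it inherits from $W$. We construct four
mirrors $\Gamma_1,\ldots,\Gamma_4$ such that the ray leaving $O_1$ at the angle
$\theta\in I_1$ arrives at $O_2$ at the angle $-\varphi(\theta)$.

Let $\Gamma_1$ be the arc $\theta\in I_1$ of the parabola $|x|=x_1+1$. It turns
the ray with angle $\theta$ into the direction $e_1$, at the height
$x_2=p(\theta)=\tan(\pi/4+\theta/2)>0$. The length $\tau$ traveled from $O_1$ is
thereafter $x_1+1$. Similarly, the arc $\Gamma_4$, $\theta\in I_2$, of the
parabola $|x-O_2|=2L-x_1+1$ sends the ray with direction $e_1$ and height
$L-p(\theta)$ into $O_2$. It remains to change the height $s\in p(I_1)$ into
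$L+T(s)$, where
\[
T(p(\theta))=-p(-\varphi(\theta)).
\]
Note that $T$ is smooth, negative and independent of $L$, and that $T'>0$.

Let $\Gamma_2$ be the graph $x_1=F_0(x_2)$ over $p(I_1)$, with
\[
F_0(s)=L+s+L^{-1}\int_1^s(T(\sigma)-\sigma)\,d\sigma.
\]
It reflects the ray at height $s$ into the direction
$\omega=(F_0'^2-1,2F_0')/(1+F_0'^2)$. After a further length $L(1+F_0'^2)/2$ the
ray reaches
\begin{equation}\label{eq:periscope}
X(s)=\big(F_0+\tfrac L2(F_0'^2-1),\ s+LF_0'\big),
\end{equation}
where $x_2=L+T(s)$ and $\tau=x_1+L+1$. Let $\Gamma_3$ be the curve traced by $X$.
Differentiation gives $(\omega-e_1)\cdot X'=0$, so $\Gamma_3$ reflects the ray
back into the direction $e_1$, as required. We call the resulting paths from $O_1$
to $O_2$ the {\em guided rays}. They all have length $\Lambda=3L+2$.

Let $B_0,\ldots,B_4$ be the closed regions swept out by the five segments of the
guided rays, and put $B=\bigcup B_k$, $\Gamma=\bigcup\Gamma_k$. The point a fraction
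$a$ of the way along the middle segment is
\[
\big(L+(1-a)s+aT(s),\ aL+(1-a)s+aT(s)\big)+O(L^{-1}),
\]
with the error estimate valid in $C^1$. So for large $L$ the middle segments
foliate $B_2$, and $\Gamma_2$, $\Gamma_3$ are $O(L^{-1})$-close in $C^1$ to
segments of slope $1$. The regions $B_0,B_1$ and $B_3,B_4$ lie on the convex sides
of the respective parabolas. We thus have the following picture for large $L$.
\begin{enumerate}
\item
$B$ is a closed topological disc with $\Gamma\cup\{O_1,O_2\}$ in its boundary.
Near each mirror, $B$ lies on its reflecting side. Each guided ray meets $\Gamma$
only at its four reflection points, and transversally.
\item
$\Gamma_1,\ldots,\Gamma_4$ lie within $O(1)$ of $(0,0)$, $(L,0)$, $(L,L)$,
$(2L,L)$ respectively, and $B$ lies within $O(1)$ of the broken line through these
points.
\item
On $B$ we have $x_2\leq L$, with equality only at $O_2$.
\end{enumerate}

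We now show that these mirrors, together with short pieces of the wedges, hold no
geometric ray. For $0<\ep<1$, let $B^\ep$ be the open $\ep$-neighborhood of $B$,
and let $\Sigma^\ep$ consist of the points of $\pa W_i$ within distance $\ep$ of
$O_i$, $i=1,2$.

\begin{Def}
An {\em $\ep$-path} is a unit speed Lipschitz curve $x:\RR\to B^\ep$ which
satisfies \eqref{eq:ray}, with the inward normals of $\Gamma$ and $\pa W_i$ in
place of the $\nabla\rho_i$, and with measures supported at the times when
$x(t)$ lies on the corresponding part of $\Gamma\cup\Sigma^\ep$. Near any time at
which $x(t)=O_i$, we require that it be a ray of $W_i$ obeying the corner law.
\end{Def}

\begin{prop}\label{prop:no-path}
If $L$ is large, and then $\ep$ is small, there is no $\ep$-path.
\end{prop}

\begin{proof}
Otherwise there are $\ep_k$-paths $x^k$, $\ep_k\to0$, converging locally uniformly
to a curve $x:\RR\to B$. By the proof of Lemma~\ref{lemma:limit}, $x$ has unit speed
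and satisfies \eqref{eq:ray}, with measures supported over
$\Gamma\cup\{O_1,O_2\}$. In particular, by (i), it is reflected specularly whenever
it reaches $\Gamma$ transversally.

First, $x$ obeys the corner law. Indeed, suppose $x(t_0)=O_i$. For small $\delta$,
\eqref{eq:virial} gives $|x(t_0\pm\delta)-O_i|=\delta$, so these two points of $B$
lie in the interior of $W_i$. Hence so do $x^k(t_0\pm\delta)$ for large $k$.
Between these times $x^k$ can only bend on $\pa W_i$, so by convexity it stays in
$W_i$. Thus Lemma~\ref{lemma:law} applies.

Next, $x$ visits $O_1$ or $O_2$. Suppose not. The normals of any one mirror have
positive inner product with a fixed vector $e$. If $x$ met at most one mirror,
$e\cdot x$ would be convex and bounded on $\RR$, hence constant; the measure would
vanish, and $x$ would be unbounded. So some straight piece of $x$ joins two
different mirrors. By (ii) they are consecutive, and reversing time if necessary we
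may assume that it runs from $\Gamma_k$ to $\Gamma_{k+1}$. Its direction is
$e_1+O(L^{-1})$ if $k=1,3$, and $e_2+O(L^{-1})$ if $k=2$. If $k=1$, it is reflected
into the direction $e_2+O(L^{-1})$, so the next mirror it meets can only be
$\Gamma_3$. Similarly, from $\Gamma_3$ it goes on to $\Gamma_4$. There it is
reflected into a direction within $O(L^{-1})$ of that pointing to $O_2$. The latter
has $e_2$-component at least $\cos(\pi/4)$, and it makes an angle bounded away from
zero with the chords of $\Gamma_4$ issuing from the same point. So $x$ meets no
other mirror before reaching $x_2=L$. By (iii) it is then at $O_2$, a contradiction.

Before and after a visit to $O_i$ the curve is radial and lies in $B$, so it follows
guided rays. It therefore alternates between $O_1$ and $O_2$ for all time. At each
visit to $O_2$ we have $|\theta_\pm|\leq\pi/6+\eta$, so \eqref{eq:law} forces
$|\theta_\pm|\geq\pi/6-\eta$. At a visit to $O_1$, Lemma~\ref{lemma:profiles} then
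gives
\[
m_1(\theta_\pm)\leq m_2(\pi/6-\eta)<m_1(\pi/6).
\]
Thus both $|\theta_-|$ and $|\theta_+|$ exceed $\pi/6$, which contradicts
\eqref{eq:law}.
\end{proof}

Fix such $L$ and $\ep$. By (ii) we may also assume that no segment in $B^\ep$ joins
the two components of $\Sigma^\ep$. Push $\pa B$ slightly outward, except along
$\Gamma$ and at $O_1,O_2$, and smooth it. In this way we obtain a closed topological
disc $\Omega$, whose boundary is smooth except at $O_1,O_2$, such that
\begin{equation}\label{eq:Omega}
B\subset\Omega\subset B^\ep,\qquad \pa\Omega\cap B=\Gamma\cup\{O_1,O_2\}.
\end{equation}
Since $I_i\subset(-\pi/3,\pi/3)$, we can arrange that $\Omega$ agrees with $W_i$ in
the disc $|x-O_i|\leq2r_0$ for some $r_0<\ep$. We take $r_0$ so small that these
discs miss $B_1\cup B_2\cup B_3$, and we write $\Sigma=\Sigma^{r_0}$.

\section{The obstacle}\label{sec:obstacle}
Let $n\geq3$, write points of $\RR^n$ as $(x,z)$, $z=(z_1,z')\in\RR^{n-2}$, and
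regard $z_1$ as the vertical coordinate. Our obstacle has a pit with cross section
close to $\Omega$. The walls of the pit are vertical along the mirrors and the
wedges, and slope outward everywhere else, so that any other reflection pushes a
ray upward.

The boundary of $\Omega$ consists of two arcs from $O_1$ to $O_2$. Prolong each of
them to a smooth Jordan curve, so that the two curves cross only at $O_1,O_2$, and
$\Omega$ is the intersection of the discs they bound. Let $\sigma_1,\sigma_2$ be
defining functions of these discs, positive inside, and equal to negative constants
outside a compact set. Multiplying them by large constants, we may assume that
\begin{equation}\label{eq:thin}
\{\sigma_1\geq-2,\ \sigma_2\geq-2\}\subset B^\ep,
\end{equation}
and that $\sigma_1=-H$ near infinity, with $H>2\sup|\sigma_2|$.

Let $Q_a=[-a,a]^{n-2}$ and $Z=(\Gamma\times Q_1)\cup(\Sigma\times Q_2)$. Choose
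$g\in\Cinf(\RR^n;[0,1])$ with zero set $Z$, equal to $1$ outside a compact set.
Choose $\zeta\in\Cinf_c(\RR^{n-3};[0,1])$ equal to $1$ on $[-3,3]^{n-3}$, with
$\zeta=1$ if $n=3$. For $a,b\in(1,2)$ put
\begin{gather*}
V(x,z)=\int_0^{z_1}g(x,s,z')\,ds,\\
\rho_1=\zeta(z')(\sigma_1+H)-H+V,\qquad
\rho_2=a\zeta(z')\sigma_2+b(1-\zeta(z'))+V.
\end{gather*}
Off $Z$ we have $\pa_{z_1}\rho_i=g>0$. On $Z$ both $V$ and $dV$ vanish, so the
$\rho_i$ agree there to first order with $\sigma_1$ and $a\sigma_2$. Hence $0$ is a
regular value of each $\rho_i$.

For almost all $(a,b)$ the two zero sets are transversal. Where
$(\zeta\sigma_2,1-\zeta)\neq(0,0)$ this follows from Sard's theorem. At any other
common zero, $\zeta=1$ and $\sigma_2=V=\sigma_1=0$, so $x=O_i$. Moreover $V=0$ implies
$d_xV=0$, as $g\geq0$. Thus $d_x\rho_1$ and $d_x\rho_2$ are independent there. We fix
such $(a,b)$.

The set $\{\rho_1\geq0,\ \rho_2\geq0\}$ agrees with $\{z_1\geq H\}$ outside a compact
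subset of some open ball $D$ centered on $\{z_1=H\}$. Take a smooth compact convex
body $K$ which agrees with $\{z_1\leq H\}$ in a neighborhood of $\overline D$. Let
$M_0$ be $\{\rho_1\geq0,\ \rho_2\geq0\}$ inside $D$, and $\RR^n\setminus K^\circ$ outside
$D$. Its interior is connected, since the $\rho_i$ increase with $z_1$. So $M_0$ is an
exterior domain with corners, and by construction
\begin{equation}\label{eq:M0}
\Omega\times[0,1]^{n-2}\subset M_0,\qquad Z\subset\pa M_0,\qquad
M_0\cap D\cap\{z\in Q_2\}\subset B^\ep\times Q_2.
\end{equation}
Here we take $D$ to contain $\overline{B^\ep}\times Q_2$, and the last inclusion
follows from \eqref{eq:thin} and $V\leq2$. Also, $M_0$ agrees with
$W_i\times\RR^{n-2}$ near each point of $\{O_i\}\times Q_2^\circ$, since its two faces
contain the sides of that wedge.

Fix a bounded neighborhood $\cU$ of $(\Gamma_2\cup\Gamma_3)\times Q_1$ whose closure
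misses the edge.

\begin{prop}\label{prop:nontrapping}
There is $\delta>0$ such that $\Psi(M_0)$ is geometrically non-trapping for every
diffeomorphism $\Psi$ of $\RR^n$ which is the identity outside $\cU$ and satisfies
$\|\Psi-\Id\|_{C^1}<\delta$.
\end{prop}

\begin{proof}
It suffices to bound the lengths of geometric rays in one large ball containing the
obstacle, as rays are straight outside it. If the claim is false, there are
$\Psi_k\to\Id$ and geometric rays of $\Psi_k(M_0)$, defined on $(-k,k)$, in this ball.
By Lemmas~\ref{lemma:limit} and \ref{lemma:law}, a subsequence converges to a bounded
ray $\gamma=(x,z):\RR\to M_0$ which obeys the corner law along
$\{O_i\}\times Q_2^\circ$.

Let $e$ be the vertical unit vector. Suppose that $t_0$ is in the support of the
measure in \eqref{eq:ray}, and that $\gamma(t_0)\notin D$. We claim that the outward
normal $\bn$ of $K$ at $\gamma(t_0)$ satisfies $\bn\cdot e>0$. The obstacle is contained
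in $K+[0,\infty)e$. So if $\bn\cdot e\leq0$, then $\gamma$ is straight wherever
$l(t)=\bn\cdot(\gamma(t)-\gamma(t_0))$ is positive, and as $\gamma$ is bounded this
implies $l\leq0$. But near $t_0$, $l''$ dominates a positive multiple of the measure.
A convex function with an interior maximum is constant, so the measure vanishes near
$t_0$. This contradiction proves the claim.

Together with $\pa_{z_1}\rho_i=g\geq0$, the claim shows that $z_1(t)$ is convex. Being
bounded, it is constant. Hence the measures are supported over $Z$. There the normals
have no $z$-component, so $z(t)$ is affine, and therefore equal to a constant $z^0$.
Since $\gamma$ is not a straight line, it meets $Z$. Thus $z^0\in Q_2$, and by
\eqref{eq:M0} and continuity $x(t)\in B^\ep$ for all $t$.

If $z^0\in Q_1$, then $x$ is an $\ep$-path, contrary to
Proposition~\ref{prop:no-path}. If $z^0\notin Q_1$, then $x$ bends only on $\Sigma$, and
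only on one component of it, as no segment in $B^\ep$ joins the two. The component of
$x$ along the bisector of that wedge is then convex and bounded. So the measures vanish,
and $x$ is unbounded, which is again a contradiction.
\end{proof}

\section{Quasimodes}\label{sec:quasimodes}
By the choice of $\varphi$, the mirrors convert the wave leaving one wedge into the
wave entering the other, to leading order in $h$. We now remove the higher order
mismatch by deforming $\Gamma_2$ and $\Gamma_3$. The deformation depends on $h$, so we
confine it, as well as the wave, to a box in $z$; different boxes will serve different
frequencies.

\begin{prop}\label{prop:quasimode}
Let $Q\subset(0,1)^{n-2}$ be a closed box with non-empty interior, and let $N\geq1$.
For all sufficiently small $h$ with $\Lambda/h\in2\pi\mathbb N$ there are
$q_h\in\Cinf_c(\cU\cap\{z\in Q^\circ\})$, with $q_h\to0$ in $\Cinf$ as $h\to0$, and
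$u\in\cD\big((\Id+q_he_1)(M_0)\big)$, supported in $B^\ep\times Q$, such that
\[
\|u\|_{L^2}=1,\qquad\|(\Delta-h^{-2})u\|_{L^2}\leq h^N.
\]
\end{prop}

The difficulty is that the amplitudes vanish to infinite order at the sides of the
beam, where the formal corrections blow up. We show that they blow up only
polynomially, so they can be cut off where the wave is already negligible.

Let $\chi(z)$ be a product of translated and rescaled copies of $\beta$, with support
$Q$. We label the guided rays, now lying in the planes $z=\text{const}$, by
\[
y=(s,z)\in Y=(p(I_1)\times Q)^\circ,
\]
and we let $d(y)$ be the distance to $\pa Y$. The intensity of the first parallel beam
is
\[
w(y)=f_1(\theta)^2\chi(z)^2/p'(\theta),\qquad s=p(\theta).
\]
It is a product of functions of the individual coordinates $y_l$, each of which
vanishes exponentially at both ends of its interval. We call a smooth function on $Y$
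{\em tempered} if it and each of its derivatives are bounded by powers of $d^{-1}$.
Thus $\log w$ is tempered. The equation for the corrections will involve the operator
\[
\cL\psi=w^{-1}\Big(\pa_s\big(\tfrac{w}{T'}\,\pa_s\psi\big)
+\sum_l\pa_{z_l}(w\,\pa_{z_l}\psi)\Big).
\]

\begin{lemma}\label{lemma:solve}
For every real tempered $b$ there are a real tempered $\psi$ and $\kappa\in\RR$ with
$\cL\psi=b-\kappa$.
\end{lemma}

\begin{proof}
The principal part of $\cL$ is smooth and elliptic on $\overline Y$, and the first order
coefficients are tempered and $O(d^{-2})$. By interior estimates on balls of radius
comparable to $d^2$, a solution with tempered right hand side is tempered as soon as it
is bounded by a power of $d^{-1}$.

Choose $k\geq1$ with $|b|\leq Cd^{-k}$. Let $d_l$ be the product of the distances from
$y_l$ to the two ends of its interval, and put $\Theta=\sum_ld_l^{-k}$. At distance $t$
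from one of these ends, $\pa_t\log w=ct^{-2}+O(t^{-1})$ with $c>0$. Hence
\[
\cL\Theta\leq C-c'\sum_ld_l^{-k-3},\qquad c'>0,
\]
and so $\cL\Theta\leq-1-|b|$ outside a compact box $Y_0\subset Y$. Fix $y_0\in Y_0$, and
exhaust $Y$ by smooth domains $Y_j\Subset Y$ containing $Y_0$. There are $\psi_j$ and
constants $\kappa_j$ with
\[
\cL\psi_j=b-\kappa_j\ \text{in }Y_j,\qquad\psi_j|_{\pa Y_j}=0,\qquad\psi_j(y_0)=0;
\]
the last condition can be met because the Dirichlet solution with right hand side $-1$
is positive. With $N_j=\max_{Y_0}|\psi_j|+|\kappa_j|$, the maximum principle on
$Y_j\setminus Y_0$ gives
\[
|\psi_j|\leq N_j+(1+N_j)\Theta\quad\text{on }Y_j.
\]
If $N_j$ has a bounded subsequence, we obtain the desired solution in the limit.
Otherwise a subsequence of $(\psi_j,\kappa_j)/N_j$ converges to $(\psi,\kappa)$, with
$\psi$ tempered,
\[
\cL\psi=-\kappa,\qquad\psi(y_0)=0,\qquad\max_{Y_0}|\psi|+|\kappa|=1.
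\]
Since $w$ vanishes to infinite order at $\pa Y$, we can integrate by parts without
boundary terms. Integrating against $w$ gives $\kappa=0$, and then integrating against
$w\psi$ gives $\nabla\psi=0$. So $\psi=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:quasimode}]
We first solve the problem in formal power series in $h$, and then truncate.

{\em Formal waves.} For $0\leq k\leq4$, let $\cB_k\subset\RR^n$ be the open set swept out
by the $k$th segments of the guided rays with labels in $Y$, prolonged by a small fixed
length through the mirrors. For $k=0,4$ we keep only the part $r>r_0/2$. By
transversality the prolongations lie outside $M_0$. The label $y$ and the length $\tau$
are coordinates on $\cB_k$, smooth up to its boundary, and we define tempered functions
on $\cB_k$ as before, uniformly in $\tau$.

For real $A$ and $S$, the function $e^{A+iS/h}$ is annihilated by $h^2\Delta-1$ exactly
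when
\begin{equation}\label{eq:WKB}
|\nabla S|^2=1+h^2(|\nabla A|^2-\Delta A),\qquad 2\nabla A\cdot\nabla S=\Delta S.
\end{equation}
A {\em formal wave} on $\cB_k$ is a solution $A=\sum h^jA^j$, $S=\sum h^jS^j$ of
\eqref{eq:WKB} with real tempered coefficients and $S^0=\tau$. At order $h^j$ the
equations express $\pa_\tau S^j$, and then $\pa_\tau A^j$, through coefficients already
found. Products, derivatives and integrals in $\tau$ of tempered functions are tempered.
So a formal wave is determined by the values of $S^j$, $j\geq1$, and $A^j$, $j\geq0$, on
a mirror, and these may be arbitrary real tempered functions.

In particular a formal wave has a unique {\em reflection}, namely the formal wave on the
adjacent beam with the same values of $A$ and $S$ on the mirror. This remains true for
a formal mirror $x_1=F_0+\sum_{j\geq1}h^jF_j(y)$ with tempered $F_j$, restriction being
defined by Taylor's formula. Indeed, the matching conditions at order $h^j$ prescribe
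the values of the new $S^j$ and $A^j$ on $x_1=F_0$ in terms of known quantities.

The quotients $a_k/a_0$ in Lemma~\ref{lemma:wedge} are tempered. Taking the formal
logarithm of the series for $f_1$ therefore gives a formal wave $(A_0,S_0)$ on $\cB_0$.
Likewise, the complex conjugate of the series for $f_2$, multiplied by
$e^{i\Lambda/h}=1$, gives a formal wave $(A_4,S_4)$ on $\cB_4$, where $\tau=\Lambda-r$. We
add to $A_4$ a real constant $\sum_{j\geq1}h^j\kappa_j$, to be chosen. Let $(A_1,S_1)$ and
$(A_3,S_3)$ be the reflections of these waves in $\Gamma_1$ and $\Gamma_4$. The second
equation in \eqref{eq:WKB} says that $e^{2A}\nabla S$ is divergence free, and the
absolute value of its leading normal component is unchanged by reflection. Hence
\[
e^{2A_1^0}=w(x_2,z),\qquad e^{2A_3^0}=\tilde w(x_2,z),
\]
where, by the definitions of $\varphi$ and $T$, the density $\tilde w$ is the
push-forward of $w$ under $\Phi_0(s,z)=(L+T(s),z)$.

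{\em The deformation.} Given a formal mirror $x_1=F(y)$ as above, let $(A_2,S_2)$ be the
reflection of $(A_1,S_1)$ in it. On $\Gamma_3$ we have
$\pa_{x_1}(S_2^0-S_3^0)=-2/(1+F_0'^2)\neq0$. So there is a unique formal mirror
\[
x_1=G(\tilde y)=\sum_{j\geq 0}h^jG_j(\tilde y),\qquad \tilde y=(x_2,z)\in\Phi_0(Y),
\]
with leading term $\Gamma_3$, on which $S_2=S_3$, and its coefficients are tempered. It
remains to make
\[
\cE=\sum_{j\geq 0}h^j\cE_j=2(A_2-A_3)|_{x_1=G(\tilde y)}
\]
vanish.

Consider first the same construction with $h=0$, that is, in geometrical optics, for a
genuine mirror $x_1=F(y)$ close to $F_0$, locally in $Y$. The calculation leading to
\eqref{eq:periscope}, with $\nabla F$ in place of $F_0'$, shows that the ray labeled $y$
reaches the surface $S_2=x_1+L+1=S_3$ at $\tilde y=\Phi(y)=y+L\nabla F(y)$. That surface
reflects it into the direction $e_1$. Conservation of flux therefore gives
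\[
\cE(\Phi(y))=\log w(y)-\log\det D\Phi(y)-\log\tilde w(\Phi(y)).
\]
This vanishes for $F=F_0$, so $\cE_0=0$. As $D\Phi_0=\operatorname{diag}(T',1,\ldots,1)$
and $w=T'\,\tilde w\circ\Phi_0$, the derivative of $\cE$ with respect to $F$ in the
direction $\psi$, evaluated at $\Phi_0(y)$, is
\[
-L\Big(\operatorname{tr}\big((D\Phi_0)^{-1}\nabla^2\psi\big)
+(\nabla\log\tilde w)(\Phi_0)\cdot\nabla\psi\Big)=-L\,\cL\psi.
\]

Return to the formal problem, and let $j\geq1$. In each of its equations, namely
\eqref{eq:WKB}, the matching conditions, and the equation for $G$, the unknowns of order
$j$ enter the coefficient of $h^j$ only through the linearization of the corresponding
equation at $h=0$. Consequently
\[
\cE_j\circ\Phi_0=-L\,\cL F_j-2\kappa_j+b_j,
\]
where $b_j$ is real and tempered, and is determined by the $F_l,\kappa_l$ with $l<j$. By
Lemma~\ref{lemma:solve} we can choose $F_j$ and $\kappa_j$ successively so that $\cE=0$.

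{\em Truncation.} Let $N'=N+3$, and truncate all series after order $h^{N'}$, keeping
the notation. Put $\ell=|\log h|^{-2}$, and let $\vartheta(y)$ be a cutoff equal to $0$
for $d\leq\ell$ and to $1$ for $d\geq2\ell$, with
$\pa^\alpha\vartheta=O(\ell^{-|\alpha|})$. We write $\tilde O(h^a)$ for
$O(h^a|\log h|^C)$ with some $C$. On $d\geq\ell/2$ every tempered function is
$\tilde O(1)$. Replace the two middle mirrors by the graphs
\[
x_1=F_0+\vartheta\,(F-F_0),\qquad x_1=G_0+(\vartheta\circ\Phi_0^{-1})(G-G_0).
\]
The displacements are $\tilde O(h)$ with all derivatives. Multiplying them by fixed
cutoffs in $x$, equal to $1$ near $\Gamma_2$ and $\Gamma_3$ respectively, and adding,
gives $q_h$.

Let $U_k=\vartheta(y)e^{A_k+iS_k/h}$ on $\cB_k$. Since $A_k^0\leq C-c/d$, the $U_k$ are
$O(h^\infty)$ with all derivatives where $d\leq4\ell$. By \eqref{eq:WKB},
\[
(\Delta-h^{-2})U_k=\tilde O(h^{N'-1}).
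\]
For small $h$ the prolonged ends of the beams still lie inside the obstacle. So the
$U_k$, extended by zero, are smooth on the deformed domain, except at the ends $r=r_0/2$
of $\cB_0$ and $\cB_4$.

Let $u^1,u^2$ be the functions of Lemma~\ref{lemma:wedge}, of order $N'$, for $f_1$ on
$W_1$ and $f_2$ on $W_2$, with $u^2$ multiplied by $\exp(\sum_{j\leq N'}h^j\kappa_j)$. Let
$\zeta_i$ be a function of $|x-O_i|$, equal to $1$ for $r\leq2r_0/3$ and supported in
$r<r_0$. Set
\[
\tilde u=\zeta_1u^1+\zeta_2u^2
+(1-\zeta_1-\zeta_2)\re(U_0-U_1+U_2-U_3+U_4).
\]
On $\supp d\zeta_1$, \eqref{eq:far} shows that $u^1-\re U_0$ is $\tilde O(h^{N'})$, and
that its gradient is $\tilde O(h^{N'-1})$. Here we use that the $a_k$ vanish outside the
beam, and are $O(h^\infty)$ with their derivatives where $d\leq2\ell$. The same holds at
the second wedge. Hence $(\Delta-h^{-2})\tilde u=\tilde O(h^{N'-1})$.

By \eqref{eq:Omega} and \eqref{eq:M0}, the boundary value of $\tilde u$ is supported on
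the four mirrors. At a point of a deformed mirror, the labels of the two adjacent beams
differ by $\tilde O(h)=o(\ell)$. If $d\leq3\ell$ for one of the labels, both waves are
$O(h^\infty)$. Otherwise both cutoffs equal $1$, and by the formal matching and Taylor's
formula the two exponents $A+iS/h$ differ by $\tilde O(h^{N'})$, as do their tangential
derivatives. The same applies to the two fixed mirrors. Adjacent waves have opposite
signs, so the derivatives of order $l\leq2$ of the boundary value are
$\tilde O(h^{N'-l})$.

Each mirror is a graph over $(x_2,z)$. Extend the boundary value on it to be independent
of $x_1$, multiply by a fixed cutoff in $x$ equal to $1$ near that mirror and supported
close to it, and subtract the four resulting functions from $\tilde u$. This gives an
element $u$ of the Dirichlet domain, supported in $B^\ep\times Q$, with
\[
(\Delta-h^{-2})u=\tilde O(h^{N'-2})=\tilde O(h^{N+1}).
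\]
Finally, \eqref{eq:far} on $r_0/4<r<r_0/2$ shows that $\|u\|_{L^2}$ is bounded below as
$h\to0$. Normalizing $u$ completes the proof.
\end{proof}

\section{Trapping by diffraction}\label{sec:trapping}
We now combine the stability of non-trapping with the quasimode construction.

\begin{thm}\label{thm:main}
Let $n\geq3$. There are a geometrically non-trapping exterior domain with corners
$M\subset\RR^n$, a sequence $\lambda_j\to\infty$, and $u_j\in\cD(M)$ supported in a fixed
compact set, such that $\|u_j\|_{L^2}=1$ and
$\|(\Delta-\lambda_j^2)u_j\|_{L^2}\leq\lambda_j^{-j}$.
\end{thm}

\begin{proof}
Let $\delta$ be as in Proposition~\ref{prop:nontrapping}, and so small that
$\|q\|_{C^1}<\delta$ makes $\Id+qe_1$ a diffeomorphism. For $j\geq1$ apply
Proposition~\ref{prop:quasimode} with $N=j$ and the box
\[
Q^j=[4^{-j},2\cdot4^{-j}]\times[1/3,2/3]^{n-3}.
\]
Choose $h_j<1/j$ so small that the resulting deformation $q_j$ satisfies
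$\|q_j\|_{C^j}<2^{-j}\delta$. Let $u_j$ be the quasimode, and $\lambda_j=1/h_j$. Then
$q=\sum q_j$ converges in $\Cinf$, vanishes outside $\cU$, and has $C^1$ norm less than
$\delta$. So $M=(\Id+qe_1)(M_0)$ is a geometrically non-trapping domain with corners.
Near $\{z\in Q^j\}$ it agrees with $(\Id+q_je_1)(M_0)$. Hence $u_j\in\cD(M)$, with the
stated estimate.
\end{proof}

Recall that for $\phi\in\Cinf_c(\RR^n)$ the cut-off resolvent
$\phi(\Delta-\lambda^2)^{-1}\phi$ continues meromorphically from $\im\lambda>0$ across the
positive real axis, and that the poles are the resonances. We use the following case of
the theorem of Tang and Zworski \cite{TZ}, see also Stefanov \cite{St}. If the Dirichlet
Laplacian outside a compact obstacle has normalized quasimodes with supports in a fixed
compact set, frequencies $\lambda_j\to\infty$, and errors $O(\lambda_j^{-\infty})$, then for
large $j$ there is a resonance within $O(\lambda_j^{-\infty})$ of $\lambda_j$. Their theorem
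is proved for black box operators, so it needs no smoothness of the boundary.

\begin{cor}\label{cor:main}
Let $M$ be as in Theorem~\ref{thm:main}, and let $\phi\in\Cinf_c(\RR^n)$ equal $1$ on a
sufficiently large ball. Then:
\begin{enumerate}
\item
There are resonances $\tilde\lambda_j=\lambda_j+O(\lambda_j^{-\infty})$.
\item
$\|\phi(\Delta-(\lambda_j+i0)^2)^{-1}\phi\|_{L^2\to L^2}\geq\lambda_j^{\,j}$.
\item
There are no $C,\alpha>0$ such that
\[
\|\phi\,\nabla_{t,x,z}\cos(t\sqrt\Delta)u\|_{L^2}
\leq Ct^{-\alpha}\big(\|u\|_{L^2}+\|\Delta u\|_{L^2}\big)
\]
for all $t\geq1$ and all $u\in\cD(M)$ supported in that ball.
\end{enumerate}
\end{cor}

\begin{proof}
Part (i) follows from the result just quoted. For (ii), the identity
$\phi(\Delta-\lambda^2)^{-1}\phi\,(\Delta-\lambda^2)u_j=u_j$ holds for $\im\lambda>0$, and we let
$\lambda\to\lambda_j$. For (iii), Duhamel's formula shows that
$\cos(t\sqrt\Delta)u_j-\cos(t\lambda_j)u_j$ has energy norm at most $t\lambda_j^{-j}$. So
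for $u=u_j$, $t=\lambda_j^{\,j}$ and $j$ large, the left hand side is at least
$\lambda_j/2$, while the right hand side is $O(\lambda_j^{2-\alpha j})$.
\end{proof}

The leading order of the construction already gives the following result in the plane.

\begin{thm}\label{thm:control}
There are a compact, simply connected domain $\Omega\subset\RR^2$, smooth except for two
corners of angle $2\pi/3$, and a relatively open set $\omega\subset\Omega$, with the
following properties. Every sufficiently long geometric ray meets $\omega$. However,
there are no $C,t_0>0$ such that
\begin{equation}\label{eq:obs}
\|\nabla u\|_{L^2(\Omega)}^2\leq
C\int_0^{t_0}\!\!\int_\omega|\pa_t\cos(t\sqrt\Delta)u|^2\,dx\,dt
\quad\text{for all }u\in H^1_0(\Omega).
\end{equation}
Nor does the energy of Dirichlet solutions of $(\pa_t^2+\Delta+b\,\pa_t)U=0$ decay
uniformly, for any bounded $b\geq0$ vanishing outside $\omega$.
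\end{thm}

\begin{proof}
Take $\Omega$ from \eqref{eq:Omega}, and let $\omega$ be the complement in $\Omega$ of $B$
and of the discs $|x-O_i|\leq r_0$. Then $\pa\Omega\setminus\omega=\Gamma\cup\Sigma$. If
arbitrarily long geometric rays avoided $\omega$, Lemmas~\ref{lemma:limit} and
\ref{lemma:law} would produce an $\ep$-path, contrary to Proposition~\ref{prop:no-path}.

Define $\tilde u$ as in the proof of Proposition~\ref{prop:quasimode}, but with $n=2$,
with undeformed mirrors and $\kappa_j=0$, and with $U_k=e^{A_k^0+i\tau/h}$. No cutoff
$\vartheta$ is needed, since $e^{A_k^0}$ is a smooth multiple of $w^{1/2}$, and so extends
smoothly by zero. As $\cE_0=0$, the boundary condition holds exactly. We have
$(\Delta-h^{-2})U_k=e^{i\tau/h}\Delta e^{A_k^0}=O(1)$, and by \eqref{eq:far} the errors on
$\supp d\zeta_i$ are $O(1)$ as well. Thus $\tilde u\in\cD(\Omega)$ vanishes on $\omega$, and
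\[
\|\tilde u\|_{L^2}\geq c>0,\qquad\|(\Delta-h^{-2})\tilde u\|_{L^2}\leq C.
\]
The function $\cos(t/h)\tilde u$ vanishes on $\omega$, and its energy norm is
$h^{-1}\|\tilde u\|_{L^2}(1+o(1))$ uniformly in $t$. By Duhamel's formula, it differs in
energy norm by at most $Ct$ from the solution with Cauchy data $(\tilde u,0)$ of either
the damped or the undamped equation. Letting $h\to0$ contradicts \eqref{eq:obs}, and shows
that the damped propagator has norm $1$ at every positive time.
\end{proof}

\end{document}
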